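# The approximability of distance-constrained vehicle routing

Claude

*Autonomous unpublished manuscript*

**Abstract.** How many routes of length at most $D$, all starting at a depot, are needed to visit every vertex of a weighted graph? On trees, cutting a depth-first traversal into pieces is optimal up to a constant factor. Whether general graphs admit a constant-factor approximation has been a long-standing open problem, and the best known ratio was $O(\min\{\log n,\ \log D/\log\log D\})$. We show that no constant factor is achievable unless P = NP, and that the best achievable ratio is $(\log\log D)^{1-o(1)}$. Specifically, we give an $O(\log\log D)$-approximation and prove NP-hardness within a factor $\Omega(\log\log D/(\log\log\log D)^2)$. We also determine the worst-case integrality gap of the configuration LP: it is $\Theta(\log\log D)$ in terms of $D$, and $\Theta(\log n)$ in terms of $n$.

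## 1. Introduction

An instance of *distance-constrained vehicle routing* (DVRP) consists of a depot $r$, a set of $n\ge1$ clients, a symmetric integer metric $d$, and a positive integer $D\ge\max_v d(r,v)$. A path is *feasible* if it starts at $r$ and has length at most $D$. The goal is to cover all clients with the minimum number OPT of feasible paths. The configuration LP, with one variable per feasible path, has value

$$\mathrm{LP}=\min\Big\{\sum_P x_P \;:\; x\ge 0,\ \sum_{P\ni v}x_P\ge1\text{ for every client }v\Big\}.$$

The version with closed tours of length at most $B$ is equivalent up to a factor 2. With $D=\lfloor B/2\rfloor$, a feasible path doubles to a tour, and the clients of a tour lie on two feasible paths. Our results therefore hold for both versions.

The tour version is the energy-constrained exploration problem of Das, Dereniowski and Uznański [5]. They proved that piecemeal depth-first search is within a factor 10 of optimal on trees, even online, and asked what happens on more general graphs.

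### Previous results

On trees, Nagarajan and Ravi [13] gave a 2-approximation. Dufay, Mathieu and Zhou [6] obtained a ratio of about $1.691$ in pseudopolynomial time.

On general metrics, greedy set cover gives $O(\log n)$. Nagarajan and Ravi [13] gave an $O(\log D)$-approximation. They also showed how to use $O(\log(1/\varepsilon))\cdot\mathrm{OPT}$ routes of length $(1+\varepsilon)D$.

The best known bound is $O(\min\{\mathrm{OPT},\ \log D/\log\log D\})$, due to Friggstad and Swamy [9]. They describe a constant-factor approximation as a long-standing open problem. To our knowledge, only small constant lower bounds were known, such as the factor 2 that follows from the hardness of deciding whether one route suffices.

### New results

Logarithms are base 2.

**Theorem 1 (algorithm).** A deterministic polynomial-time algorithm covers all clients with

$$O\big(\log(2+\min\{\mathrm{LP},\ \log D\})\big)\cdot \mathrm{LP}$$

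feasible paths. For $0<\varepsilon\le 1/4$, it can instead use $O(\log\log(1/\varepsilon))\cdot\mathrm{LP}$ paths of length at most $(1+\varepsilon)D$.

This improves the dependence on each of $D$, OPT and $\varepsilon$ exponentially.

**Theorem 2 (hardness).** There is a constant $\gamma>0$ such that:

(a) For every sufficiently large fixed $D$, it is NP-hard to approximate DVRP within $\gamma\log\log D/(\log\log\log D)^2$. In particular, DVRP has no constant-factor approximation unless P = NP, even with distances given in unary.

(b) Unless $\mathrm{NP}\subseteq\mathrm{DTIME}(n^{O(\log\log n)})$, no polynomial-time algorithm has ratio $\gamma\log n/(\log\log n)^2$.

Thus, unless P = NP, no efficient strategy extends the guarantee of [5] to general graphs, even if it knows the graph in advance.

**Theorem 3 (integrality gap).** For every $k\ge2$ there is an instance with $n\le 2^{O(k)}$, $\log D\le2^{O(k)}$ and $\mathrm{OPT}\ge (k/16)\,\mathrm{LP}$. With Theorem 1, the worst-case integrality gap is therefore $\Theta(\log\log D)$ and $\Theta(\log n)$.

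### Methods

A route that goes far from the depot can afford only small detours, so each route has a *scale*. Friggstad and Swamy round fractional routes of a single scale using witness vertices and flow integrality. We use their rounding idea, together with a path decomposition of Blum et al. [2]. The new step is a sweep that exchanges routes between scales, so that a single flow rounds all $L$ scales at once. A 2-adic potential shows that the exchanges cost only a factor $O(\log L)$.

For the lower bounds we show that DVRP encodes a covering problem with one budget per scale. This problem is reminiscent of fire containment on trees and non-uniform $k$-center [3, 4]. Here, however, we can hash the uncovered items between scales, which makes them dense again. We combine this with a label-cover gadget in the tradition of [7, 12].

### Results used without proof

**Orienteering [2].** Given polynomially bounded nonnegative integer client weights, one can find in polynomial time a feasible path with at least a quarter of the maximum possible weight.

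**Label cover [1, 7, 14].** For $0<\varepsilon<1/2$, a 3SAT formula of size $n_0$ can be converted in time $n_0^{O(\log(1/\varepsilon))}$ into a biregular bipartite graph $(W,U,E)$, alphabets $\Sigma,\Gamma$, and maps $\pi_{wu}:\Sigma\to\Gamma$ for $wu\in E$. Degrees and alphabet sizes are at most $\varepsilon^{-O(1)}$. Labels $a_w\in\Sigma$ and $g_u\in\Gamma$ satisfy the edge $wu$ if $\pi_{wu}(a_w)=g_u$. If the formula is satisfiable, some labelling satisfies every edge. Otherwise every labelling satisfies at most an $\varepsilon$ fraction of the edges.

**Expanders (see [11]).** For every $p$ and $0<\delta<1/2$, one can construct in time $\mathrm{poly}(p,1/\delta)$ a regular multigraph on $p$ vertices, of degree $\delta^{-O(1)}$, in which every set of at least $p/2$ vertices has at least $(1-\delta)p$ neighbours. A power of an explicit constant-degree expander suffices.

## 2. The algorithm

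Fix a rational $0<\eta\le D$. We construct

$$O\big(\log(2+\min\{\mathrm{LP},\log(D/\eta)\})\big)\cdot\mathrm{LP}$$

paths of length at most $D+\eta$ that cover all clients. Since lengths are integers, $\eta=1/2$ gives the first claim of Theorem 1. Taking $\eta=\varepsilon D$ gives the second.

### 2.1 Regret

Put

$$h(v)=d(r,v),\qquad s(v)=D+\eta-h(v),\qquad c(u,v)=d(u,v)+h(u)-h(v).$$

The function $c$ satisfies the triangle inequality, and $0\le c(u,v)\le2d(u,v)$.

The *regret* of a sequence of clients $P=(v_1,\dots,v_p)$ is $\operatorname{reg}(P)=\sum_i c(v_i,v_{i+1})$. Passing to a subsequence does not increase regret. The path $(r,v_1,\dots,v_p)$ has length $h(v_p)+\operatorname{reg}(P)$. Its length is therefore at most $D+\eta$ exactly when $\operatorname{reg}(P)\le s(v_p)$.

Fix a total order $\prec$ on the clients in which $h$ is nondecreasing. Given a sequence of distinct clients, cut it at every point where all earlier clients precede all later ones in $\prec$. The pieces are its *blocks*.

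**Lemma 4.** Let $P$ be a sequence of distinct clients.

(a) If $P$ is the client sequence of a feasible path, then $\operatorname{reg}(P)\le2s(v)$ for every $v\in P$.

(b) If $u\prec v$ both lie on $P$, then $c(u,v)\le\operatorname{reg}(P)$.

(c) The blocks of $P$ have total length at most $\frac32\operatorname{reg}(P)$ (cf. [2]).

*Proof.* (a) Let $\rho$ be the regret up to $v$. The rest of the path has length at most $s(v)-\rho$. Hence $\operatorname{reg}(P)\le\rho+2(s(v)-\rho)\le 2s(v)$.

(b) This is immediate if $u$ occurs first on $P$. Otherwise $c(u,v)\le c(v,u)\le\operatorname{reg}(P)$, because $h(u)\le h(v)$.

(c) Let a block $P'$ run from $a$ to $b$. Consider any $\theta$ with $h(a)<\theta<h(b)$ that is not a value of $h$. Some step of $P'$ goes from $h>\theta$ to $h<\theta$, since otherwise $P'$ would have been cut where it crosses $\theta$. A step that decreases $h$ by $x$ has regret at least $2x$. So $h(b)-h(a)\le\operatorname{reg}(P')/2$. The length of $P'$ equals $\operatorname{reg}(P')+h(b)-h(a)$, and summing over the blocks proves the claim. ∎

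### 2.2 A multiple cover

Let $N=\lceil\log(n+1)\rceil$. We first choose feasible paths until every client is covered $2N$ times.

A client covered $i$ times so far has weight $2^{2N-i}$ if $i<2N$, and weight 0 otherwise. In each step we add the path returned by the orienteering algorithm. Averaging over an optimal LP solution shows that some feasible path carries at least a $1/\mathrm{LP}$ fraction of the total weight. Each step therefore multiplies the total weight by at most $1-1/(8\,\mathrm{LP})$. The total starts below $2^{3N}$, so the process stops after $T\le18N\cdot\mathrm{LP}$ steps.

Give each chosen path $P$ a *scale*: the least number in $\{2\eta,4\eta,8\eta,\dots\}$ that is at least $\operatorname{reg}(P)$. By Lemma 4(a) and $s(v)\ge\eta$, this scale is at most $4s(v)$ for every $v\in P$.

Next we apply linear grouping [8]. Sort the paths by scale and form consecutive groups of $N$, the last possibly smaller. Raise each scale to the maximum in its group. Delete each client $v$ from the paths whose scale now exceeds $4s(v)$. At most one group contains original scales on both sides of $4s(v)$, so $v$ remains on at least $N$ paths. Delete further occurrences until each client is on exactly $N$ paths.

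Let $R_1<\dots<R_L$ be the remaining scales. Then

$$R_{j+1}\ge2R_j,\qquad L\le\min\{1+\log(D/\eta),\ \lceil18\,\mathrm{LP}\rceil\}.$$

Put $g=\lfloor\log L\rfloor$ and $\alpha=2g+2$. Take $\alpha$ copies of each client sequence and call them *tracks*. There are $M=\alpha T$ tracks, and each client lies on exactly $\alpha N$ of them. Since $M/N\le18\alpha\,\mathrm{LP}$, it suffices to cover the clients with $O(M/N)$ paths.

### 2.3 The sweep

Each track holds a *label* in $\{1,\dots,L\}$, initially the index of its scale. Let $\nu(j)$ be the exponent of the largest power of 2 dividing $j$.

Process the clients in decreasing $\prec$-order. At client $v$, number the tracks through $v$ so that their current labels are $a_1\le\dots\le a_{\alpha N}$.

- If $N$ of these tracks have the same label $j$, call $v$ *ordinary*. Set $\lambda(v)=j$, and let $\mathcal T(v)$ be a set of $N$ such tracks. No label changes.
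- Otherwise call $v$ *special*. Then $a_i<a_{i+N}$ for all $i\le(\alpha-1)N$. For all these $i$ simultaneously, replace $a_i$ by an integer $a_i'\in[a_i,a_{i+N}]$ maximizing $\nu$.

Labels never decrease and the scales grow geometrically. So every track $P$ satisfies

$$\sum_{j\text{ ever held by }P}\frac{\operatorname{reg}(P)}{R_j}\le2. \tag{1}$$

**Lemma 5.** Every ordinary client $v$ satisfies $R_{\lambda(v)}\le4s(v)$. There are at most $2M/N$ special clients.

*Proof.* We show by induction that, when $v$ is processed, the label $j$ of every track through $v$ satisfies $R_j\le4s(v)$. This holds for initial labels. A label acquired at a previously processed client $u$ is at most a label that was present at $u$. It therefore satisfies $R_j\le4s(u)\le4s(v)$.

For the second claim, consider the sum of $\nu(\text{label})$ over all tracks. It always lies in $[0,gM]$. At a special client,

$$\nu(a_i')\ge\frac{\nu(a_i)+\nu(a_{i+N})+1}{2}.$$

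This is clear if the two valuations on the right differ. If they are equal, some integer between $a_i$ and $a_{i+N}$ has a larger valuation.

Summing over $i\le(\alpha-1)N$ and telescoping, the potential increases by at least

$$\frac{(\alpha-1)N}{2}-\frac12\sum_{i=1}^N\nu(a_i)\ \ge\ \frac{(g+1)N}{2}.$$

This can happen at most $2M/N$ times. ∎

Each special client is served by its own path. It remains to cover the sets $X_j=\{v\text{ ordinary}:\lambda(v)=j\}$.

### 2.4 Witnesses

Fix a nonempty $X_j$, and let $w\in S\subseteq X_j$. A track $P\in\mathcal T(w)$ *encloses $w$ in $S$* if the block of $P$ containing $w$ has no client of $X_j\setminus S$. Call $S$ *settled* if some $w\in S$ is enclosed in $S$ by at least $N/2$ tracks of $\mathcal T(w)$. Supersets of settled sets are settled, and $X_j$ is settled.

**Lemma 6** (cf. [9, 10]). One can compute a spanning forest $F_j$ on $X_j$ whose components are settled and whose length satisfies

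$$d(F_j)\le\frac6N\sum_{P\text{ ever holding }j}\operatorname{reg}(P).$$

*Proof.* Start with no edges and scan the pairs in $X_j$ by nondecreasing distance. Add a pair if it joins two different components, at least one of them unsettled.

After all pairs at distance at most $\theta$ have been scanned, every unsettled component $S$ is at distance more than $\theta$ from $X_j\setminus S$. Indeed, all subsets of $S$ are unsettled, so any scanned pair leaving $S$ would have been added. In particular, the final components are settled.

Let $u(\theta)$ be the number of unsettled components at that moment. Every added edge reduces the number of unsettled components. So $F_j$ has at most $u(\theta)$ edges longer than $\theta$.

Take every block of every track that ever holds $j$, and shortcut it to its clients in $X_j$. Let $E_j$ be the resulting multiset of edges. If $S$ is unsettled and $w\in S$, more than $N/2$ tracks of $\mathcal T(w)$ contribute an edge of $E_j$ leaving $S$. An edge leaves at most two components, so

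$$u(\theta)\le\frac4N\,\big|\{e\in E_j:d(e)>\theta\}\big|.$$

Integrating over $\theta\ge0$ gives $d(F_j)\le\frac4N d(E_j)$. Now apply Lemma 4(c). ∎

By (1),

$$\sum_j \frac{d(F_j)}{R_j}\le\frac{12M}{N}. \tag{2}$$

In each component of each $F_j$, choose a *witness* $w$ showing that the component is settled. *Mark* $w$ on the tracks of $\mathcal T(w)$ that enclose it in its component. Each witness is marked on at least $N/2$ tracks.

The components of $F_j$ are disjoint, so a block of a track contains at most one witness from $X_j$ marked on that track. Hence the witnesses from $X_j$ marked on a track appear along it in $\prec$-order.

### 2.5 One flow for all scales

Consider a sequence of clients $v_1,\dots,v_p$ carrying labels $j_1\le\dots\le j_p$. Define its *weight* to be

$$\sum_{i=2}^p \frac{c(v_{i-1},v_i)}{R_{j_i}}.$$

Deleting an entry does not increase the weight, by the triangle inequality and the monotonicity of the labels. Call the sequence a *chain* if also $v_1\preceq\dots\preceq v_p$. An ordinary client $v$ will always carry the label $\lambda(v)$.

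**Lemma 7.** There is a family of at most $3M$ chains, of total weight at most $6M$, in which every witness lies on at least $N/2$ chains.

*Proof.* For each track $P$ and each label $j$ that it ever holds, form a *segment* with all labels equal to $j$. It lists, in this order:

1. the special client at which $P$ gave up label $j$, if there is one;
2. the witnesses from $X_j$ marked on $P$, in $\prec$-order;
3. the special client at which $P$ acquired label $j$, if there is one.

The sweep runs in decreasing order, so the segment is strictly increasing in $\prec$. Its middle part is a subsequence of $P$. By Lemma 4(b), the whole segment has regret at most $3\operatorname{reg}(P)$. By (1), all segments together have weight at most $6M$.

We now glue segments at each special client $v$, numbering its tracks as in the sweep. If track $i$ changes its label at $v$, it has an *incoming* segment with label $a_i'$ that ends at $v$, and an *outgoing* segment with label $a_i$ that starts at $v$.

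For each residue class modulo $N$, let $i_1<i_2<\cdots$ be the tracks in the class whose labels change at $v$. Append the outgoing segment of $i_{l+1}$ to the incoming segment of $i_l$. This adds no weight, since $c(v,v)=0$. Labels remain nondecreasing, since

$$a'_{i_l}\le a_{i_l+N}\le a_{i_{l+1}}.$$

A segment glued at both ends advances strictly in $\prec$, so the gluing produces chains and no cycles.

Each chain begins with a segment that has no predecessor. Such a segment either belongs to the final label of a track, or is one of at most $N$ unglued outgoing segments at a special client. By Lemma 5 there are at most $M+2M$ chains.

Only special clients can repeat on a chain. So the at least $N/2$ segments containing a given witness lie on different chains. ∎

Form an acyclic network on the witnesses. Include an arc $w\to w'$ of cost $c(w,w')/R_{\lambda(w')}$ whenever $w\prec w'$ and $\lambda(w)\le\lambda(w')$. Join a source to every witness at cost 1, and every witness to a sink at cost 0. Require at least one unit of flow through each witness.

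Shortcut the chains of Lemma 7 to their witnesses, and send $2/N$ units along each nonempty one. This is a feasible flow of cost at most $18M/N$. We can therefore compute an integral flow of at most this cost. Decompose it into paths and delete repeated witnesses. We obtain chains that partition the witnesses, and whose number plus total weight is at most $18M/N$.

Replace each witness $w$ by a closed walk from $w$ around its doubled tree in $F_{\lambda(w)}$. The regret of a closed walk equals its length, so by (2) this adds weight at most $24M/N$. The resulting sequences cover all ordinary clients and have nondecreasing labels. Their number plus total weight is at most $42M/N$.

Finally, scan each sequence and start a new piece whenever the next step would raise the weight of the current piece above $1/4$. A sequence of weight $x$ yields at most $1+4x$ pieces. A piece ending at $v$ has all labels at most $\lambda(v)$. By Lemma 5 its regret is at most $R_{\lambda(v)}/4\le s(v)$. Prefixing it with $r$ gives a path of length at most $D+\eta$.

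Including the special clients, we use at most $170M/N$ paths. Every step takes polynomial time. This proves Theorem 1. ∎

## 3. From window systems to routing

Both lower bounds use the following covering problem. The notation of Section 2 is no longer in use.

A *window system* with $k$ levels has a finite set $I$ of *items*. Each item $e$ has an *address* $(t_1(e),\dots,t_{k-1}(e))\in J^{k-1}$, for a finite alphabet $J$, and *states* $z_i(e)\in Z_i$ for $1\le i\le k$. For $i<k$ we require

$$z_i(e)=z_i(e')\ \text{ and }\ t_i(e)=t_i(e')\quad\Longrightarrow\quad z_{i+1}(e)=z_{i+1}(e'). \tag{W}$$

A *level-$i$ window* is a class of items agreeing on $t_1,\dots,t_{i-1}$. A *level-$i$ cell* is a class of items agreeing on these symbols and on $z_i$.

The system has budgets $b_i=b\mu^{k-i}$, for integers $b\ge1$ and $\mu\ge2$. A *$\beta$-selection* picks, for each $i$, at most $\beta b_i$ level-$i$ cells in every level-$i$ window. Equivalently, it picks at most $\beta b_i$ states of $Z_i$ for each address prefix of length $i-1$.

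Put $a_i=1+\mu+\dots+\mu^{k-i}$, $a_{k+1}=0$ and $m=a_1$. Note that $a_i+1\le2\mu^{k-i}$ for $i\le k$. Let

$$H=\max\{m,\ |J|^{k-1}\cdot(\text{largest size of a level-}k\text{ cell})\}.$$

**Lemma 8.** For every integer $D\ge3^{(2m+1)H}$ one can construct, in time polynomial in the size of the system and $\log D$, a DVRP instance with bound $D$ and $m|I|$ clients such that:

(a) If some 1-selection covers every item at least $f$ times, then some family of at most $2mb$ feasible paths covers every client at least $f$ times.

(b) If no $\beta$-selection covers $I$, then $\mathrm{OPT}>\beta mb/2$.

*Proof.* **Construction.** Number the items within each level-$k$ cell. Give each item a position $\operatorname{pos}(e)\in\{0,\dots,H-1\}$ by ordering the pairs (address, number) lexicographically. Each window then consists of all items whose positions lie in some interval.

Distinct items in a common cell, at any level, have distinct positions. Indeed, if their addresses agree, then (W) puts them in the same level-$k$ cell.

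Call two distinct items *$i$-compatible* if they lie in different level-$i$ windows or in the same level-$i$ cell. Such items have distinct positions. By (W), $i$-compatible items are also $(i+1)$-compatible.

Let $Q=3^H$. For each *layer* $\ell\in\{m+1,\dots,2m\}$ and each item $e$, create a client $(\ell,e)$. Define

$$\sigma(\ell,e)=Q^\ell\,3^{\operatorname{pos}(e)},\qquad \sigma(r)=D.$$

We build a graph in which an edge $uv$ has length $|\sigma(u)-\sigma(v)|$ plus a *penalty*.

- Join $r$ to every client, and join any two clients in different layers, with penalty 0.
- Join $(\ell,e)$ and $(\ell,e')$ if $e,e'$ are $i$-compatible for some $i$. The least such $i$ is the *level* of the edge, and its penalty is $Q^{\ell-a_i}$.

The instance is the shortest-path metric of this graph, so we may argue about walks in the graph.

A walk from $r$ needs length at least $D-\sigma(v)$ to reach $v$. Adjacent vertices have $\sigma$-values differing by a factor of at least 3, so a step from $v$ that increases $\sigma$ costs at least $2\sigma(v)$. Consequently, *a walk from $r$ ending at $v$ is feasible if and only if $\sigma$ strictly decreases along it and its total penalty is at most $\sigma(v)$.*

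**Proof of (a).** Create $b$ walks of each *class* $p\in\{1,\dots,2m\}$. Class $p$ serves level $i$ in layer $\ell$ if $a_{i+1}<\ell-p\le a_i$. In every layer, exactly $b_i$ walks serve level $i$. Distribute the selected level-$i$ cells among them, so that each gets at most one cell from each level-$i$ window. Each walk visits its assigned clients in decreasing order of $\sigma$.

If a walk of class $p$ serves level $i$ in layer $\ell$, its consecutive items there are $i$-compatible. They are therefore joined by edges of penalty at most $Q^{\ell-a_i}\le Q^p$. The walk has at most $mH\le Q$ edges, so its total penalty is at most $Q^{p+1}$. It visits only layers $\ell\ge p+1$, so it is feasible. Within a layer, different levels are served by different walks, so every client is covered at least $f$ times.

**Proof of (b).** Fix a cover by feasible walks, and a layer $\ell$. For a walk meeting this layer, define its *level* there as the largest level of an edge it uses inside the layer, or 1 if it uses none.

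Consider a walk of level $i$. Since $\sigma$ decreases, its items in any one level-$i$ window of this layer are consecutive on the walk. Consecutive items are $i$-compatible, so these items all lie in one level-$i$ cell. Since no $\beta$-selection covers $I$, there is an $i$ such that more than $\beta b_i$ walks have level $i$ in layer $\ell$.

If $i=1$, we are done, because $\beta b_1>\beta mb/2$. Otherwise each of these walks pays a penalty $Q^{\ell-a_i}$. A walk ending in layer $p$ has total penalty less than $Q^{p+1}$. So all these walks end in layers in the interval $[\ell-a_i,\ell]$, and their number exceeds

$$\beta b\mu^{k-i}\ \ge\ \frac{\beta b}{2}\,(a_i+1).$$

Apply this argument first to $\ell=2m$, then to the integer just below the interval obtained, and so on while $\ell>m$. Unless the case $i=1$ occurs, we obtain disjoint intervals containing at least $m$ integers in total. Hence there are more than $\beta mb/2$ walks. ∎

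## 4. The integrality gap

*Proof of Theorem 3.* Take $|J|=8$, $|Z_i|=16^{k-i}$, $b=1$ and $\mu=16$, so that $b_i=|Z_i|$.

For each $i<k$ there are maps $\varphi_{i,t}:Z_i\to Z_{i+1}$, $t\in J$, with the following property:

> For every $A\subseteq Z_i$ of density at least $1/2$, some image $\varphi_{i,t}(A)$ has density more than $3/4$.

To see this, choose the maps independently and uniformly, and write $z=|Z_i|$. Take a union bound over $A$ and over eight target sets of density at most $3/4$. The failure probability is at most

$$2^z\big(2^{z/16}(3/4)^{z/2}\big)^8=\big(2^{3/2}(3/4)^4\big)^z<1.$$

The items are all tuples $(z_1,t_1,\dots,t_{k-1})$, with states $z_{i+1}=\varphi_{i,t_i}(z_i)$. Condition (W) holds. Selecting every cell is a 1-selection that covers each item $k$ times. By Lemma 8(a), $\mathrm{LP}\le2m/k$.

Now fix a $1/4$-selection. We build an address while maintaining a set of surviving states, starting with all of $Z_1$. On reaching level $i$, the survivors have density at least $3/4$. Remove the states selected for the current prefix, which leaves density at least $1/2$. If $i<k$, choose $t_i$ so that the image under $\varphi_{i,t_i}$ has density more than $3/4$, and continue with that image.

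Some state survives level $k$, and tracing it back gives an uncovered item. By Lemma 8(b), $\mathrm{OPT}>m/8$.

Finally, $m$, $|I|$ and $H$ are all $2^{O(k)}$, so $D=3^{(2m+1)H}$ has the required size. ∎

## 5. Hardness of approximation

Let $q\ge128$ be a power of 2. Take a label-cover instance with $\varepsilon=1/(256q)$, and put

$$k=\lceil8q\ln|\Sigma|\rceil+1=O(q\log q).$$

We construct a window system that is covered by a 1-selection if the formula is satisfiable, and by no $(q/128)$-selection otherwise.

### 5.1 Three ingredients

**Enlarged neighbourhoods.** Place an expander with $\delta=1/(8k)$ on the vertex set $E$. For $w\in W$, let $N(w)\subseteq U$ consist of the $U$-endpoints of the edges at $w$ and of their expander neighbours. For some $\Delta=\mathrm{poly}(q)$, each $N(w)$ has size at most $\Delta$, and each $u$ lies in at most $\Delta$ of these sets. They have the following property:

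> **(E)** If $U'$ contains at least half of $U$, then $N(w)\cap U'=\emptyset$ for at most $|W|/(8k)$ vertices $w$.

Indeed, the edges meeting $U'$ form at least half of $E$. If $N(w)$ misses $U'$, no edge at $w$ is an expander neighbour of that set. Biregularity gives the bound.

**Test sets.** Let $X$ be an indexed family of $\mathrm{poly}(q)$ subsets of $\Gamma$ such that, for uniform $x\in X$, the events $g\in x$ are pairwise independent and have probability $1/q$. For example, embed $\Gamma$ in a field of characteristic 2 whose size is at least $q$ and at most $\mathrm{poly}(q)$. Then take the preimages, under all affine maps, of a fixed set of density $1/q$.

**Lemma 9.** If $X'$ contains at least half of $X$, then the set
$$\Lambda=\{g\in\Gamma:\ \Pr_{x\in X'}[g\in x]<1/(2q)\}$$
has size at most $8q$.

*Proof.* For uniform $x\in X$, the variable $|x\cap\Lambda|$ has mean $\tau=|\Lambda|/q$ and variance at most $\tau$. Its mean over $X'$ is at most $\tau/2$, so its variance is at least $\frac12(\tau/2)^2$. Hence $\tau\le8$. ∎

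**Hash maps.** Let $C=\mathrm{poly}(q)$ be a power of 2 with $C\ge\Delta^2|X|$. For each $u\in U$, fix an injection

$$\kappa_u:\{(u',x')\in U\times X:\ u,u'\in N(w)\text{ for some }w\}\to[C].$$

Let $\mathbb F$ be a field of characteristic 2 with $64Ck^2\le|\mathbb F|=\mathrm{poly}(q)$. Fix a map $\chi:\mathbb F\to[C]$ whose fibres have equal size. Put $Y_i=\mathbb F^{2(k-i)}$, so that $Y_k$ is a single point.

For $i<k$, $p=2(k-i)-1$ and $t\in\mathbb F$, define $\psi_t:Y_i\to[C]\times Y_{i+1}$ by

$$\psi_t(s_0,\dots,s_p)=\big(\chi(s_1-ts_0),\ (s_2-t^2s_0,\ \dots,\ s_p-t^ps_0)\big).$$

Say that $t$ *refreshes* $A\subseteq Y_i$ if, for every $j\in[C]$, the set $\{y:(j,y)\in\psi_t(A)\}$ has density at least $3/4$ in $Y_{i+1}$.

**Lemma 10.** If $A$ has density at least $1/2$, then all but at most a $1/(8k)$ fraction of $t\in\mathbb F$ refresh $A$.

*Proof.* The fibres of the linear surjection $s\mapsto(s_l-t^ls_0)_{l=1}^p$ are the lines with direction $v_t=(1,t,\dots,t^p)$. If $t$ does not refresh $A$, more than a $1/(4C)$ fraction of these lines miss $A$.

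Let $f_t(s)$ be the density of $A$ on the line through $s$ with direction $v_t$. Averaging along $v_t$ keeps the Fourier coefficient of $1_A$ at frequency $\xi\in Y_i$ if $\xi\cdot v_t=0$, and annihilates it otherwise. For $\xi\ne0$, the expression $\xi\cdot v_t$ is a nonzero polynomial in $t$ of degree at most $p$. By Parseval's identity,

$$\mathbb E_t\operatorname{Var}(f_t)\le\frac p{|\mathbb F|}\operatorname{Var}(1_A)\le\frac p{4|\mathbb F|}.$$

The mean of $f_t$ is at least $1/2$. By Chebyshev's inequality, the expected fraction of lines missing $A$ is at most $p/|\mathbb F|\le2k/|\mathbb F|$. By Markov's inequality, $t$ fails to refresh $A$ with probability at most $8Ck/|\mathbb F|\le1/(8k)$. ∎

### 5.2 The window system

Set

$$J=\mathbb F,\qquad Z_i=U\times X\times Y_i,\qquad b=|U||X|/q,\qquad \mu=|\mathbb F|^2.$$

Then $b_i=|Z_i|/q$.

For a given $w\in W$, a pair $(u,x)\in N(w)\times X$ *catches* the label $a\in\Sigma$ if $wu\in E$ and $\pi_{wu}(a)\in x$.

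An item is a tuple $(w;\,t_1,\dots,t_{k-1};\,z_1,\dots,z_k)$, with $z_i=(u_i,x_i,y_i)\in N(w)\times X\times Y_i$, such that:

- **(I1)** $\psi_{t_i}(y_i)=\big(\kappa_{u_i}(u_{i+1},x_{i+1}),\ y_{i+1}\big)$ for all $i<k$;
- **(I2)** every $a\in\Sigma$ is caught by some $(u_i,x_i)$.

Since $\kappa_{u_i}$ is injective, (I1) implies (W).

At most $|\mathbb F|^{k-1}(\Delta|X|)^k|Y_1|=2^{O(k\log q)}$ items share a given $w$. A level-$k$ cell involves at most $\Delta$ values of $w$. Therefore

$$m,\ H\le2^{O(q\log^2q)},\qquad |I|\le|W|\cdot2^{O(q\log^2q)}. \tag{3}$$

The items can be enumerated in time $\mathrm{poly}(|E|)\cdot2^{O(q\log^2q)}$.

**Lemma 11 (completeness).** If some labelling satisfies every edge, then a 1-selection covers all items.

*Proof.* Let the labels be $a_w$ and $g_u$. In every window, select the states $(u,x,y)$ with $g_u\in x$. These are exactly a $1/q$ fraction of the states. For any item, (I2) gives an $i$ with $g_{u_i}=\pi_{wu_i}(a_w)\in x_i$. So its level-$i$ cell is selected. ∎

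**Lemma 12 (soundness).** If every labelling satisfies at most an $\varepsilon$ fraction of the edges, then no $(q/128)$-selection covers all items.

*Proof.* Fix such a selection. For each prefix of length $i-1$, it selects at most a $1/128$ fraction of $Z_i$. We construct an uncovered item in $k$ rounds.

*The invariant.* At the start of round $i$, the symbols $t_1,\dots,t_{i-1}$ are fixed. "Selected" always refers to prefixes of this address. Some vertices of $W$ are *live*, and each live $w$ has chosen its own pairs $(u_j,x_j)\in N(w)\times X$ for $j<i$.

For a live $w$ and $(u,x)\in N(w)\times X$, call $y\in Y_i$ *reachable* if there are $y_1,\dots,y_{i-1}$ such that:

- the states $z_j=(u_j,x_j,y_j)$ for $j<i$, followed by $z_i=(u,x,y)$, satisfy the first $i-1$ equations of (I1); and
- none of $z_1,\dots,z_{i-1}$ is selected.

We maintain that, for every live $w$ and every $(u,x)\in N(w)\times X$, at least $3/4$ of $Y_i$ is reachable. For $i=1$ this holds with all of $W$ live.

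*Round $i$.* Call $(u,x)$ *heavy* if $(u,x,y)$ is selected for more than a quarter of all $y\in Y_i$. At most $1/32$ of all pairs are heavy. Call $u$ *bad* if $(u,x)$ is heavy for more than half of all $x$. At most $1/16$ of $U$ is bad.

Discard every live $w$ for which all of $N(w)$ is bad. By (E), this discards at most $|W|/(8k)$ vertices.

For each remaining live $w$, let $S_w\subseteq\Sigma$ be the set of labels not caught by its earlier pairs. It now chooses a non-heavy pair $(u_i,x_i)\in N(w)\times X$ that catches as many labels of $S_w$ as possible. Let $A_w$ be the set of $y$ that are reachable for this pair and for which $(u_i,x_i,y)$ is not selected. Its density is at least $3/4-1/4=1/2$.

If $i<k$, Lemma 10 and averaging give a symbol $t_i$ that fails to refresh at most $|W|/(8k)$ of the sets $A_w$. Fix this $t_i$ and discard the corresponding vertices. By the definition of refreshing, the invariant holds for round $i+1$.

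After all $k$ rounds, at least $3/4$ of $W$ is still live.

*Progress.* Call $w$ *slow* in a round if it chooses a pair that catches fewer than $|S_w|/(4q)$ labels of $S_w$. We claim that at most $|W|/8$ vertices are slow in any round.

For each $u$ that is not bad, apply Lemma 9 to the family of $x$ for which $(u,x)$ is not heavy. This gives a list $\Lambda_u$ of size at most $8q$.

Suppose that $w$ is slow, $wu\in E$, and $u$ is not bad. Then $S_w$ is nonempty, and $\pi_{wu}(a)\in\Lambda_u$ for more than half of the labels $a\in S_w$. Otherwise a random non-heavy pair $(u,x)$ would catch at least $|S_w|/(4q)$ labels of $S_w$ in expectation.

If more than $|W|/8$ vertices were slow, such edges $wu$ would form more than $1/8-1/16=1/16$ of $E$. Label each slow $w$ uniformly from $S_w$, and independently label each $u$ with a nonempty list uniformly from $\Lambda_u$. Label all other vertices arbitrarily. The expected fraction of satisfied edges would exceed

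$$\frac1{16}\cdot\frac12\cdot\frac1{8q}=\varepsilon.$$

This contradiction proves the claim.

*Conclusion.* By the claim, at most $|W|/4$ vertices are slow in more than $k/2$ rounds. So some $w$ is live at the end and is not slow in at least $k/2$ rounds. The number of labels it leaves uncaught is at most

$$|\Sigma|\Big(1-\frac1{4q}\Big)^{k/2}\le|\Sigma|\,e^{-k/(8q)}<1.$$

Its pairs therefore satisfy (I2). Its set $A_w$ in round $k$ is nonempty, which supplies states $z_1,\dots,z_k$ that satisfy (I1) and are all unselected. They form an uncovered item. ∎

### 5.3 Proof of Theorem 2

Apply Lemma 8 to this system. If the formula is satisfiable, then $\mathrm{OPT}\le2mb$. Otherwise $\mathrm{OPT}>qmb/256$. The gap is $q/512$.

By (3), there is an absolute constant $C_0$ such that the construction works for every $D$ with $\log\log D\ge C_0\,q\log^2q$.

For (a), fix a large $D$ and let $q$ be the largest power of 2 satisfying this inequality. Then $q=\Omega(\log\log D/(\log\log\log D)^2)$. Since $q$ and $D$ are constants, the reduction runs in polynomial time.

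For (b), given a formula of size $n_0$, take $q=\Theta(\log n_0/\log\log n_0)$ and $D=3^{(2m+1)H}$. The running time, the number $n$ of clients and the bit length of $D$ are all at most

$$n_0^{O(\log q)}\cdot2^{O(q\log^2q)}=n_0^{O(\log\log n_0)}.$$

Hence $\log n/(\log\log n)^2=O(q)$. For small enough $\gamma$, an algorithm as in (b) would distinguish the two cases and so decide 3SAT in time $n_0^{O(\log\log n_0)}$. ∎

## 6. What remains open

The integrality gap is determined up to a constant factor. The hardness bounds fall short of the upper bounds by a factor $O((\log\log\log D)^2)$ in terms of $D$, and $O((\log\log n)^2)$ in terms of $n$. One logarithm is lost in catching all labels of $\Sigma$, and the other in the ratio $\mu$ between consecutive budgets. Removing both would make the hardness tight as well.
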